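\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

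\begin{document}

\title{Ancona inequalities along generic rays in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ancona inequalities along almost every sample path for random walks on lattices, and on other Zariski dense discrete subgroups, of semisimple Lie groups of higher rank. An entropy condition on opposite Weyl chambers takes the place of negative curvature. On every such group it holds for a dense set of finitely supported walks. In $\SL_3(\R)$ it holds whenever the harmonic measure has dimension less than $3$, and hence for every finitely supported admissible walk if the group is not a lattice.

For lattices, we deduce that Martin kernels converge in a linear neighborhood of almost every Lyapunov ray. Thus an open cone of directions in a Weyl chamber collapses to one minimal Martin point, in contrast with Brownian motion. Conversely, for a symmetric walk on a cocompact or irreducible lattice, the inequalities force the harmonic measure to be singular.
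\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated non-amenable group with identity $e$. We call a probability measure $\mu$ on $\Gamma$ \emph{admissible} if its support is finite and generates $\Gamma$ as a semigroup. Write $\mu^n$ for its convolution powers. The Green function and the Martin kernel of the $\mu$-random walk are
\[
\cG(x,y)=\sum_{n\ge0}\mu^n(x^{-1}y),\qquad \cK(x,y)=\cG(x,y)/\cG(e,y).
\]
The limits of $\cK(\cdot,y)$ as $y\to\infty$ form the Martin boundary $\partial_{\mathcal M}\Gamma$. The minimal harmonic functions among them form $\partial^m_{\mathcal M}\Gamma$; see \cite{Woess}.

The principal tool for comparing this boundary with a geometric one is the \emph{Ancona inequality}
\[
\cG(x,y)\le C\,\cG(x,z)\,\cG(z,y)\qquad\text{for $z$ between $x$ and $y$.}
\]
Ancona \cite{Ancona} proved it along all geodesics of a hyperbolic group. Gekhtman--Gerasimov--Potyagailo--Yang \cite{GGPY} extended it to transition points in relatively hyperbolic groups. Cordes--Dussaule--Gekhtman \cite{CDG} treated Morse geodesics in hierarchically hyperbolic groups, and Mathieu--Sisto \cite{MS} obtained related estimates along sample paths in acylindrically hyperbolic groups. Recently Liu--Yang \cite{LY} proved the inequality along Morse geodesics in any non-amenable group, and along generic rays for geometric actions with contracting elements. They deduced that Martin kernels converge in linear neighborhoods of generic rays.

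Each of these results needs a hyperbolic direction. Cocompact lattices of higher rank have none, and neither does $\SL_n(\Z)$ for $n\ge3$ \cite{DMS}. For them, the problem of boundary maps raised in \cite[Problem 1.1]{LY} leads to the following question.

\begin{prob}\label{prob}
Can Ancona inequalities, and the resulting boundary maps, hold along generic rays in a lattice of higher rank?
\end{prob}

The computable models suggest that they cannot. Consider Brownian motion on a higher rank symmetric space \cite{GJT}, or the Cartesian walk on a product of trees \cite{PW}. There, conditioned paths spread out inside flats, and the limit of the Martin kernel changes with the direction in a Weyl chamber. We show that many finitely supported walks on lattices behave in the opposite way.

\subsection{The partial boundary map}

Throughout, $G$ is a connected semisimple real algebraic group of real rank at least two, without compact factors. The subgroup $\Gamma<G$ is finitely generated, discrete and Zariski dense, and $\mu$ is admissible on $\Gamma$. We write $K$ for a maximal compact subgroup, $\fa^+\subset\fa$ for a closed Weyl chamber, and $P$ for the associated minimal parabolic subgroup. The flag manifold is $\cF=G/P$, and the symmetric space is $\mathbb X=G/K$ with base point $o$.

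Let $\omega=(g_n)_{n\in\Z}$ be independent elements of law $\mu$. Define the two-sided \emph{sample path} by $X_0=e$ and $X_n=X_{n-1}g_n$. It has a forward limit flag $\xi$, whose law $\nu$ is the harmonic measure, and a backward limit flag $\eta$, of law $\check\nu$. Let $\lambda\in\fa^+$ be the Lyapunov vector and $h$ the asymptotic entropy of $\mu$. The \emph{Lyapunov ray} of a flag $\xi=kP$, with $k\in K$, is $c_\xi(t)=k\exp(t\lambda)o$.

\begin{thm}\label{thm:map}
Let $\Gamma$ be a cocompact or an irreducible lattice in $G$. The following holds for an $\ell^1$-dense set of admissible measures $\mu$. If $G=\SL_3(\R)$, it holds for every admissible $\mu$ with $\dim\nu<3$.

There are $\kappa'>0$, a $\Gamma$-invariant set $\Lambda\subset\cF$ of full $\nu$-measure, and an equivariant injection $\partial\Psi:\Lambda\to\partial^m_{\mathcal M}\Gamma$, such that for $\xi\in\Lambda$ and $y_j\in\Gamma$,
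\[
t_j\to\infty\ \text{ and }\ d_{\mathbb X}\bigl(y_jo,c_\xi(t_j)\bigr)\le\kappa' t_j\quad\Longrightarrow\quad y_j\to\partial\Psi(\xi).
\]
\end{thm}

The map $\partial\Psi$ is the one given by the identification of the Poisson boundary \cite{Led,Kai}. What is new is convergence at linear distance from the sample path. The sequences allowed here include an open set of directions in the Weyl chamber, which gives the following.

\begin{cor}\label{cor:visual}
For these measures on a cocompact lattice, the orbit map does not extend continuously from the Martin compactification to the visual compactification of $\mathbb X$.
\end{cor}

\subsection{Ancona inequalities}

Let $B(x,t)$ denote closed balls in a word metric on $\Gamma$. For $\kappa>0$, the \emph{linear neighborhoods} of the two halves of the sample path are
\[
\cN^\pm_\kappa=\bigcup_{n\ge0}B(X_{\pm n},\kappa n).
\]

\begin{defn}\label{def:GA}
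The measure $\mu$ has the \emph{generic Ancona property} if there are $\kappa>0$ and a finite random variable $C(\omega)$ such that, almost surely,
\begin{equation}\label{ancona}
\cG(x,y)\le C(\omega)\,\cG(x,e)\,\cG(e,y)\qquad\text{for all }x\in\cN^-_\kappa,\ y\in\cN^+_\kappa .
\end{equation}
\end{defn}

The reverse inequality always holds, with constant $\cG(e,e)$. By stationarity, \eqref{ancona} also holds around each point $X_k$. By the ergodic theorem, one constant works for a set of times $k$ of density as close to $1$ as we wish. These points play the role of the good points of \cite{LY}.

\begin{thm}\label{thm:dense}
For every admissible $\mu$ and every $t\in(0,1)$, there is a finite symmetric set $\Sigma\subset\Gamma$ such that $(1-t)\mu+t\,\mathrm{Unif}(\Sigma)$ has the generic Ancona property. So does every sufficiently close measure with the same support.
\end{thm}

In two basic cases of rank two, the property follows from strictness in the inequality $h\le2\rho(\lambda)$. Here $2\rho$ is the sum of the positive roots.

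\begin{thm}\label{thm:ranktwo}
Assume that $G=\SL_3(\R)$, or that $\Gamma$ is an irreducible lattice in $G=\SL_2(\R)\times\SL_2(\R)$. If $h<2\rho(\lambda)$, then $\mu$ has the generic Ancona property.

For $G=\SL_3(\R)$ the hypothesis is equivalent to $\dim\nu<3$. It holds for every admissible $\mu$ if $\Gamma$ is not a lattice.
\end{thm}

Some hypothesis of this kind is needed.

\begin{thm}\label{thm:singular}
Let $\Gamma$ be a cocompact or an irreducible lattice in $G$. If $\mu$ has the generic Ancona property, then $\nu$ or $\check\nu$ is singular with respect to Lebesgue measure.
\end{thm}

For a symmetric walk on a lattice of $\SL_3(\R)$ we therefore have
\[
\dim\nu<3\quad\Longrightarrow\quad\text{generic Ancona property}\quad\Longrightarrow\quad\nu\text{ is singular}.
\]
This ties Problem \ref{prob} to the singularity conjecture of Kaimanovich--Le Prince \cite{KLP}, recently proved for cocompact Fuchsian groups by B\'enard \cite{Benard} and Kosenko--Tiozzo \cite{KT}.

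Theorems \ref{thm:dense} and \ref{thm:ranktwo} come from one criterion. The flags $\eta$ and $\xi$ span a maximal flat. Each closed Weyl chamber $\fc\subset\fa$ determines a flag $\zeta_\fc(\eta,\xi)$ at infinity of this flat, with $\zeta_{\fa^+}=\xi$ and $\zeta_{-\fa^+}=\eta$. The \emph{entropy of $\fc$} is the information that this flag carries about the first step:
\[
h_\fc=H(g_1)-H\bigl(g_1\mid \eta,\ \zeta_\fc(\eta,\xi)\bigr).
\]
For $\SL_d(\R)$ these numbers are among the entropies introduced by Ledrappier--Lessa \cite{LL}.

\begin{thm}\label{thm:main}
Suppose that there is a linear form $\varphi$ on $\fa$, positive on $\fa^+\setminus\{0\}$, such that
\begin{equation}\label{cond}\tag{E}
h_\fc+h_{-\fc}>h\qquad\text{for every Weyl chamber $\fc$ that meets $\ker\varphi\setminus\{0\}$.}
\end{equation}
Then $\mu$ has the generic Ancona property, and $\log C(\omega)$ has an exponential tail.
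\end{thm}

For a product of two rank one groups, \eqref{cond} says that the Furstenberg entropies of the two factor boundaries add up to more than $h$. Cartesian product walks give equality.

\begin{rem}
Our rays are generic for the harmonic measure, whereas those of \cite{LY} are generic for Patterson--Sullivan measures. We make no claim about Lebesgue-generic rays. We also do not prove that \eqref{cond} is necessary, or that $h<2\rho(\lambda)$ implies \eqref{cond} outside the cases of Theorem \ref{thm:ranktwo}.
\end{rem}

\subsection{On the proofs}

The earlier proofs rest on the fact that a detour around a hyperbolic direction is long. In a flat, a parallel detour need not be longer, so we count detours instead.

Take two paths with the same endpoints that run through the same flat at a large distance from each other. Suppose that their offset points into the chamber $\fc$. From the offset, the first path can read off its flag $\zeta_\fc$ and the second its flag $\zeta_{-\fc}$. This constrains their next steps, at a total cost of $h_\fc+h_{-\fc}$ per unit of time. Two paths that stay together pay only $h$. Under \eqref{cond}, staying apart is therefore exponentially unlikely.

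This picture resembles the localization of directed polymers in strong disorder \cite{CSY}, and the comparison of two paths is the replica method of that subject. No result about polymers is used. The passage from an estimate on detours to the Ancona inequality, and then to convergence of Martin kernels, follows the pattern of \cite{Ancona,CDG,LY}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:blocks} cuts sample paths into blocks, most of which are good. Section \ref{sec:two} proves the estimate on detours, and Section \ref{sec:ancona} deduces Theorem \ref{thm:main}. We verify \eqref{cond} in Section \ref{sec:verify} and construct the boundary map in Section \ref{sec:map}. Section \ref{sec:singular} proves Theorem \ref{thm:singular}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Trajectories}
Fix a finite symmetric generating set $S\supset\supp\mu$, with word metric $d_S$. Definition \ref{def:GA} does not depend on $S$. A \emph{trajectory} is a finite sequence $(y_0,\dots,y_m)$ whose \emph{weight} $\prod_j\mu(y_{j-1}^{-1}y_j)$ is positive. We write $\wt(\cA)$ for the total weight of a set $\cA$ of trajectories. Thus $\cG(x,y)$ is the weight of all trajectories from $x$ to $y$. It is finite because $\Gamma$ is non-amenable. Cutting at the first visit to $z$ gives
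\begin{equation}\label{super}
\cG(x,z)\,\cG(z,y)\le\cG(e,e)\,\cG(x,y).
\end{equation}
Fix $A\ge1$ with the following two properties. First, $|B(x,t)|\le e^{At}$ for all $t\ge0$. Second, any $x,x'$ are joined by a trajectory of length at most $A\,d_S(x,x')$ and weight at least $e^{-A\,d_S(x,x')}$. Then
\begin{equation}\label{harnack}
\cG(x,y)\le e^{A(d_S(x,x')+d_S(y,y'))}\,\cG(x',y').
\end{equation}

\subsection{Flags and flats}
Write $P=M\exp(\fa)N$, with $M$ the centralizer of $\fa$ in $K$. Let $W$ be the Weyl group and $w_0$ its longest element. Give $\fa$ the norm induced by $\mathbb X$, and fix a Riemannian distance $d$ on $\cF$.

Two flags are \emph{opposite} if the pair lies in the open orbit $\cF^{(2)}=G\cdot(w_0P,P)$. A \emph{frame} of $(\eta,\xi)\in\cF^{(2)}$ is an element $u\in KN$ with $u(w_0P,P)=(\eta,\xi)$. It is unique up to right multiplication by $M$. The frames of a compact set of pairs form a compact set. For $\fc=w\fa^+$ put
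\[
\zeta_\fc(\eta,\xi)=uwP .
\]
This map is continuous and $G$-equivariant. The flag $\zeta_\fc(\eta,\xi)$ is opposite to $\xi$ only when $\fc=-\fa^+$.

Let $\sigma$ be the Iwasawa cocycle, defined by $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. Put $a_\xi(x)=\sigma(x,x^{-1}\xi)$, so that $a_\xi(xg)=a_\xi(x)+a_{x^{-1}\xi}(g)$. Fix $C_0$ with $|\sigma(g,\cdot)|\le C_0$ for all $g\in\supp\mu$.

Let $u$ be a frame of $(\eta,\xi)$ and $u_x$ a frame of $(x^{-1}\eta,x^{-1}\xi)$. The elements $xu_x$ and $u$ differ by an element of $M\exp(\fa)$, the stabilizer of $(w_0P,P)$. Comparing Iwasawa decompositions gives
\begin{equation}\label{frame}
xu_x\in u\,M\exp(a_\xi(x)).
\end{equation}
Hence, for any $x,y\in G$ and a suitable choice of the frames $u_x,u_y$,
\begin{equation}\label{offset}
x^{-1}y=u_x\exp\bigl(a_\xi(y)-a_\xi(x)\bigr)\,u_y^{-1}.
\end{equation}

For each $g\in G$ choose a Cartan decomposition $g=k\exp(b)k'$ with $b\in\fa^+$, and set $U(g)=kP$.

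\begin{lem}\label{lem:cartan}
For every compact $L\subset G$ and $r>0$ there is $D>0$ with the following property. Let $u,u'\in L$, and let $s\in w\fa^+$ satisfy $|\alpha(s)|\ge D$ for all roots $\alpha$. Then $d\bigl(U(u\exp(s)u'^{-1}),uwP\bigr)<r$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $t_n=u_n\exp(s_n)u_n'^{-1}=k_n\exp(b_n)k_n'$, with $w$ fixed and $D\to\infty$. We may assume that $u_n,u_n',k_n,k_n'$ converge. Since $b_n-w^{-1}s_n$ is bounded, every positive root tends to infinity along both $b_n$ and $w^{-1}s_n$. The exponentials of such sequences converge to the constant map $P$, locally uniformly on the open dense set of flags opposite to $w_0P$. So for a generic flag $\zeta$, the sequence $t_n\zeta$ tends both to $\lim k_nP$ and to $\lim u_nwP$. These limits are therefore equal, a contradiction.
\end{proof}

\subsection{Random products}
Facts (R1)--(R3) below are due to Furstenberg, Guivarc'h--Raugi, Gol'dsheid--Margulis and Le Page; see \cite[Chapters 10 and 13]{BQ}. For (R4) see \cite{KV}. They apply equally to the reversed walk $(X_{-n})_{n\ge0}$.
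\begin{enumerate}
\item[(R1)] The measure $\nu$ is the unique $\mu$-stationary probability on $\cF$, and $X_n\nu\to\delta_\xi$ almost surely. For every flag $\zeta$, $\nu$-almost every flag is opposite to $\zeta$.
\item[(R2)] The vector $\lambda=\int\sigma\,d\mu\,d\nu$ lies in the interior of $\fa^+$. By the ergodic theorem, $a_\xi(X_n)/n\to\lambda$ almost surely.
\item[(R3)] For every $r>0$, $\ \sup_{\zeta,\zeta'\in\cF}\PP\bigl(d(X_n\zeta,X_n\zeta')\ge r\bigr)\to0$.
\item[(R4)] Almost surely $-\frac1n\log\mu^n(X_n)\to h$. Moreover $0<h\le H(\mu)$.
\end{enumerate}
The flag $\eta$ is a function of $(g_n)_{n\le0}$, and $\xi$ is a function of $(g_n)_{n\ge1}$. They are therefore independent and almost surely opposite. Shifting $\omega$ by $k$ replaces them by $X_k^{-1}\eta$ and $X_k^{-1}\xi$. Since $\mu$ is admissible, all $\Gamma$-translates of $\nu$ are equivalent.

\section{Good blocks}\label{sec:blocks}

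This section does not use \eqref{cond}. The first lemma says that the flag $\zeta_\fc$, even when known only approximately, confines a block of $\ell$ steps to a set of probability about $e^{-\ell h_\fc}$.

\begin{lem}\label{lem:good}
For every $\eps\in(0,1)$ there are an integer $\ell\ge1/\eps$, a number $r>0$, a compact set $Q\subset\cF^{(2)}$, an open set $\cU\subset\cF\times\Gamma\times\cF$, and Borel maps $E_\fc$ from $\cF\times\cF$ to the subsets of $\supp\mu^\ell$, with the following properties. First,
\begin{equation}\label{small}
\mu^\ell\bigl(E_\fc(\eta,\zeta)\bigr)\le e^{-(h_\fc-\eps)\ell}\qquad\text{for all }\fc,\eta,\zeta.
\end{equation}
Second, $\PP\bigl((\eta,X_\ell,X_\ell^{-1}\xi)\in\cU\bigr)>1-\eps$. Third, whenever $(\eta,g,g^{-1}\xi)\in\cU$:
\begin{enumerate}
\item[(G1)] $(\eta,\xi)\in Q$;
\item[(G2)] $\mu^\ell(g)\ge e^{-(h+\eps)\ell}$;
\item[(G3)] $|a_\xi(g)-\ell\lambda|<\eps\ell$;
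\item[(G4)] $g\in E_\fc(\eta,\zeta)$ for every chamber $\fc$ and every flag $\zeta$ with $d(\zeta,\zeta_\fc(\eta,\xi))<r$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\fc$ and write $\zeta=\zeta_\fc(\eta,\xi)$. The conditional law of $\zeta$ given $\eta$ is the image $\nu^\eta$ of $\nu$ under $\zeta_\fc(\eta,\cdot)$. By equivariance, the image of $g\nu$ under this map is $g\nu^{g^{-1}\eta}$. Let $f_g(\eta,\cdot)$ be a jointly Borel version of its density with respect to $\nu^\eta$. Almost surely,
\[
f_{gg'}(\eta,\zeta)=f_g(\eta,\zeta)\,f_{g'}(g^{-1}\eta,g^{-1}\zeta),\qquad
\PP(X_\ell=g\mid\eta,\zeta)=\mu^\ell(g)\,f_g(\eta,\zeta).
\]
The second identity is Bayes' formula, since $X_\ell^{-1}\xi$ has law $\nu$ and is independent of $(\eta,X_\ell)$. For $\ell=1$ it shows that $\log f_{g_1}(\eta,\zeta)$ is integrable with mean $h_\fc$. By the first identity and the ergodic theorem, $\frac1\ell\log f_{X_\ell}(\eta,\zeta)\to h_\fc$ almost surely. Put
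\[
E^0_\fc(\eta,\zeta)=\{g\in\supp\mu^\ell:\ f_g(\eta,\zeta)\ge e^{(h_\fc-\eps)\ell}\}.
\]
Since $\sum_g\mu^\ell(g)f_g=1$, this set almost surely satisfies \eqref{small}.

By this, (R2) and (R4), we can fix $\ell\ge1/\eps$ so that the following holds with probability greater than $1-\eps/3$: the element $g=X_\ell$ satisfies (G2) and (G3), and belongs to $E^0_\fc(\eta,\zeta_\fc(\eta,\xi))$ for every $\fc$.

Each map $E^0_\fc$ takes finitely many values. By inner regularity, there are disjoint compact sets $Z_{\fc,1},Z_{\fc,2},\dots\subset\cF\times\cF$, finite in number, on each of which $E^0_\fc$ is constant and satisfies \eqref{small}. We choose them so that their union contains $(\eta,\zeta_\fc(\eta,\xi))$ with probability greater than $1-\eps/(3|W|)$. Use the maximum distance on $\cF\times\cF$. Choose $r$ so that, for each $\fc$, these compact sets are more than $4r$ apart. On the $2r$-neighborhood of $Z_{\fc,j}$, let $E_\fc$ be the value of $E_\fc^0$ on $Z_{\fc,j}$. Elsewhere let $E_\fc$ be empty.

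Finally, take an open set $Q^0\subset\cF^{(2)}$, of probability greater than $1-\eps/3$, whose closure $Q$ is a compact subset of $\cF^{(2)}$. Let $\cU$ consist of the triples $(\eta,g,g^{-1}\xi)$ such that:
\begin{itemize}
\item $(\eta,\xi)\in Q^0$, and (G2) and (G3) hold;
\item for every $\fc$, the pair $(\eta,\zeta_\fc(\eta,\xi))$ is at distance less than $r$ from some $Z_{\fc,j}$ on which $E_\fc^0$ contains $g$.
\end{itemize}
These conditions are open and imply (G1)--(G4).
\end{proof}

Put $\gamma_i=X_{i\ell}^{-1}X_{(i+1)\ell}$, $\eta_i=X_{i\ell}^{-1}\eta$ and $\xi_i=X_{i\ell}^{-1}\xi$. The $i$-th block is \emph{good} if $(\eta_i,\gamma_i,\xi_{i+1})\in\cU$, and \emph{bad} otherwise. We call $\omega$ \emph{$n$-typical} if at most $3\eps n$ of the blocks $0,\dots,n-1$ are bad.

\begin{lem}\label{lem:LD}
There are $c,C>0$ such that $\PP(\omega\text{ is not $n$-typical})\le Ce^{-cn}$ for all $n$.
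\end{lem}

\begin{proof}
Choose a compact set $\cU'\subset\cU$ of probability greater than $1-\eps$. Choose $r'>0$ so that moving the flags of a triple of $\cU'$ by less than $2r'$ keeps it in $\cU$. Fix a flag $\zeta_*$ and an integer $m$, and put
\[
\xi_i'=\gamma_i\cdots\gamma_{i+m-1}\zeta_*,\qquad \eta_i'=\gamma_{i-1}^{-1}\cdots\gamma_{i-m}^{-1}\zeta_* .
\]
Let $F_i$ be the event $d(\xi_{i+1},\xi'_{i+1})\ge r'$, and $F_i'$ the event $d(\eta_i,\eta_i')\ge r'$. Let $F_i''$ be the event that no triple of $\cU'$ has middle entry $\gamma_i$ and flags at distance less than $r'$ from $\eta_i'$ and $\xi_{i+1}'$. If block $i$ is bad, one of these three events occurs.

By (R3), for large $m$,
\[
\PP\bigl(F_i\mid(\gamma_j)_{j>i+m}\bigr)\le\eps/4,\qquad \PP\bigl(F_i'\mid(\gamma_j)_{j<i-m}\bigr)\le\eps/4 .
\]
It follows that $\PP(F_i'')\le3\eps/2$. Restrict $i$ to a residue class modulo $2m+1$. The events $F_i''$ are then independent. The indicators of the $F_i$, read in decreasing order of $i$, are dominated by independent Bernoulli variables of parameter $\eps/4$. So are those of the $F_i'$, read in increasing order. The three parameters add up to $2\eps$, and Hoeffding's inequality completes the proof.
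\end{proof}

\section{Two paths in the same flat}\label{sec:two}

Normalize the form $\varphi$ by $\varphi(\lambda)=1$. In this section, the constants implicit in $O(\cdot)$ depend only on $G$, $\mu$ and $\varphi$. In particular, they do not depend on $\eps$ or $\ell$.

\subsection{Matching the blocks}
An \emph{$\eps$-path of length $n$} is a sequence $a_0=0,a_1,\dots,a_n$ in $\fa$ with $|a_{i+1}-a_i|\le C_0$, in which all but at most $3\eps n$ of the indices $i<n$ are declared \emph{good}. For good $i$ we require $|a_{i+1}-a_i-\lambda|\le\eps$. By (G3), if $\omega$ is $n$-typical, then $a_i=a_\xi(X_{i\ell})/\ell$ is an $\eps$-path whose good indices are the good blocks.

\begin{lem}\label{lem:match}
For every small $\eps>0$ and every $D>0$ there are $J$ and $n_0$ with the following property. Let $(a_i)$ and $(b_j)$ be $\eps$-paths of lengths $n\ge n_0$ and $n'$, with $|a_n-b_{n'}|\le2C_0$. Then $n'=(1+O(\eps))n$. Moreover, there are good indices $i_1<\dots<i_p$ and $j_1<\dots<j_p$, with $p\ge(1-O(\eps))n$, such that each $s=b_{j_k}-a_{i_k}$ satisfies
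\[
|\varphi(s)|\le J+1\qquad\text{and}\qquad|\alpha(s)|\ge D\ \text{ for every root }\alpha .
\]
\end{lem}

\begin{proof}
We have $a_n=n\lambda+O(\eps n)$ and $b_{n'}=n'\lambda+O(\eps n')$. This gives the estimate on $n'$ once $n\ge1/\eps$.

Let $\chi=\min_{\alpha>0}\alpha(\lambda)>0$. For small $\eps$, a good step raises every positive root by at least $\chi/2$. It raises $\varphi$ by at least $\tau=1-\eps\|\varphi\|\ge1/2$. Call $i$ a \emph{record} if it is good and $a_i-a_{i'}\in\fa^+$ for all $i'\le i$.

We claim that only $O(\eps n)$ indices are not records. Fix a positive root $\alpha$ and consider the nonnegative integers
\[
\Delta_i=\Bigl\lceil\tfrac2\chi\Bigl(\max_{i'\le i}\alpha(a_{i'})-\alpha(a_i)\Bigr)\Bigr\rceil,\qquad\Delta_0=0 .
\]
A step that is not good raises $\Delta_i$ by $O(1)$. A good step does not raise it, and lowers it by at least one if it is positive. So there are $O(\eps n)$ good indices with $\Delta_i>0$. Summing over $\alpha$ proves the claim.

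If $i<i'$ are records, then $a_{i'}-a_{i+1}\in\fa^+$. Hence
\begin{equation}\label{records}
\varphi(a_{i'}-a_i)\ge\tau,\qquad\alpha(a_{i'}-a_i)\ge\chi/2\quad\text{for all }\alpha>0 .
\end{equation}
Define the \emph{level} of a record $i$ to be $\lfloor\varphi(a_i)/\tau\rfloor$. It increases strictly with $i$ and lies in $[0,(1+O(\eps))n]$. So the levels of records occupy all but $O(\eps n)$ of the integers in this interval. The same statements hold for $(b_j)$.

For $v\in\{1,\dots,J\}$, match a record $i$ of the first path with a record $j$ of the second when the level of $j$ exceeds that of $i$ by $v$. This matching is increasing, and its pairs satisfy $|\varphi(b_j-a_i)|\le J+1$. It has at least $(1-O(\eps))n$ pairs if $n\ge J/\eps$.

For fixed $i$ and $\alpha$, \eqref{records} shows that at most $4D/\chi+1$ records $j$ satisfy $|\alpha(b_j-a_i)|<D$. A given pair $(i,j)$ is matched for at most one $v$. If $J$ is large in terms of $D$ and $\eps$, then for some $v$ at most $\eps n$ matched pairs violate the condition on roots. Discard these pairs.
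\end{proof}

\subsection{Detours are exponentially unlikely}
Given $R,\theta>0$ and integers $a\le b$, let $\cA(a,b)$ be the set of trajectories $(y_0,\dots,y_m)$ from $X_a$ to $X_b$ such that
\[
\#\bigl\{j:\ d_S(y_j,\{X_a,\dots,X_b\})\le R\bigr\}\le\theta(b-a).
\]

\begin{prop}\label{prop:detour}
Under \eqref{cond}, there are $R,\theta,c,C>0$ such that for all $T\ge0$,
\[
\EE\left[\frac{\wt(\cA(0,T))}{\cG(e,X_T)}\right]\le Ce^{-cT}.
\]
\end{prop}

\begin{proof}
Call a chamber \emph{transverse} if it meets $\ker\varphi\setminus\{0\}$. Let $\delta>0$ be the minimum of $h_\fc+h_{-\fc}-h$ over the transverse chambers. We choose constants in the following order.
\begin{enumerate}
\item[(C1)] Take $\eps$ small, depending only on $G,\mu,\varphi,\delta$. Let $\ell,r,Q,E_\fc$ be given by Lemma \ref{lem:good}. Let $L$ be the compact set of frames of pairs in $Q$.
\item[(C2)] Let $D$ be given by Lemma \ref{lem:cartan} for $L$ and $r$. Let $J$ be given by Lemma \ref{lem:match}.
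\item[(C3)] Choose $J'$ so that every $s\in\fa$ with $|\varphi(s)|\le J+1$ and $|s|>J'$ lies only in transverse chambers. This is possible because $|\varphi(s)|/|s|$ is bounded below on each of the other chambers.
\item[(C4)] Using discreteness of $\Gamma$, choose $R$ so that $B(e,R)$ contains $\Gamma\cap L\exp(s)L^{-1}$ whenever $|s|\le J'\ell$. Put $\theta=\eps/\ell$.
\end{enumerate}

The ratio in the statement is at most $1$, so we may assume that $T$ is large. Let $Y_m=g_1'\cdots g_m'$ be a second $\mu$-random walk, independent of $\omega$. Let $\mathcal E_m$ be the event that $(Y_0,\dots,Y_m)\in\cA(0,T)$. The expectation to be estimated equals
\begin{equation}\label{sum}
\sum_{m\ge0}\EE\bigl[\mathbf 1_{\mathcal E_m}/\cG(e,X_T)\bigr].
\end{equation}
For fixed $m$, define
\[
\omega'=(\dots,g_{-1},g_0,\ g_1',\dots,g_m',\ g_{T+1},g_{T+2},\dots),
\]
with $g_0$ in position $0$. This sequence has the same law as $\omega$ and is independent of $(g_1,\dots,g_T)$. On $\mathcal E_m$ we have $Y_m=X_T$, so $\omega$ and $\omega'$ have the same limit flags $\eta,\xi$. Put $n=\lfloor T/\ell\rfloor$ and $n'=\lfloor m/\ell\rfloor$.

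\medskip\noindent\textbf{Step 1: both paths may be assumed typical.}
The event that $\omega$ is not $n$-typical contributes at most its probability to \eqref{sum}. This is exponentially small in $T$ by Lemma \ref{lem:LD}.

If $\omega$ is $n$-typical and $\mathcal E_m$ occurs, then $C_0m\ge|a_\xi(X_T)|\ge T|\lambda|/2$. So only the terms with $m\ge T|\lambda|/(2C_0)$ remain. Let $\mathcal B$ be the event that $\omega'$ is not $n'$-typical. Conditioning on $\omega'$ gives
\[
\EE\left[\frac{\mathbf 1_{\mathcal B}\,\mathbf 1_{\{X_T=Y_m\}}}{\cG(e,X_T)}\right]
=\EE\left[\mathbf 1_{\mathcal B}\,\frac{\mu^T(Y_m)}{\cG(e,Y_m)}\right]\le\PP(\mathcal B).
\]
By Lemma \ref{lem:LD}, the sum of these probabilities over the remaining $m$ is exponentially small in $T$.

Let $\mathcal E_m'$ be the part of $\mathcal E_m$ on which $\omega$ is $n$-typical and $\omega'$ is $n'$-typical. Use (G2) for the good blocks of $\omega$, and the smallest positive value of $\mu$ for all other steps. On $\mathcal E_m'$ this gives
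\begin{equation}\label{lower}
\cG(e,X_T)\ge\mu^T(X_T)\ge e^{-(h+O(\eps))T}.
\end{equation}

\medskip\noindent\textbf{Step 2: the offset constrains the next two blocks.}
Assume that $\mathcal E'_m$ occurs. Write $x_i=X_{i\ell}$ and $y_j=Y_{j\ell}$. The sequences $a_\xi(x_i)/\ell$ and $a_\xi(y_j)/\ell$ are $\eps$-paths of lengths $n$ and $n'$. Their endpoints differ by at most $2C_0$, since $X_T=Y_m$. Lemma \ref{lem:match} shows that $n'\le2n$ and provides matched pairs $(i,j)$.

Discard the pairs for which $y_j$ is within distance $R$ of $\{X_0,\dots,X_T\}$. There are at most $\theta T\le2\eps n$ of them, so at least $(1-O(\eps))n$ pairs remain. Take one, and put $s=(a_\xi(y_j)-a_\xi(x_i))/\ell$. By \eqref{offset},
\[
x_i^{-1}y_j=u\exp(\ell s)\,u'^{-1},
\]
where $u$ is a frame of $(x_i^{-1}\eta,x_i^{-1}\xi)$ and $u'$ is a frame of $(y_j^{-1}\eta,y_j^{-1}\xi)$. Both frames lie in $L$, by (G1). Since $d_S(x_i,y_j)>R$, (C4) gives $|s|>J'$. By (C3), $s$ lies in a transverse chamber $\fc$.

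Apply Lemma \ref{lem:cartan} to $x_i^{-1}y_j$ and to its inverse. We obtain
\[
d\bigl(U(x_i^{-1}y_j),\ \zeta_\fc(x_i^{-1}\eta,x_i^{-1}\xi)\bigr)<r,\qquad
d\bigl(U(y_j^{-1}x_i),\ \zeta_{-\fc}(y_j^{-1}\eta,y_j^{-1}\xi)\bigr)<r .
\]
Both blocks are good, so (G4) yields
\begin{equation}\label{constraint}
x_i^{-1}x_{i+1}\in E_\fc\bigl(x_i^{-1}\eta,\,U(x_i^{-1}y_j)\bigr),\qquad
y_j^{-1}y_{j+1}\in E_{-\fc}\bigl(y_j^{-1}\eta,\,U(y_j^{-1}x_i)\bigr).
\end{equation}
The two sets in \eqref{constraint} do not involve $\xi$. They are determined by $\eta$, $x_i$ and $y_j$.

\medskip\noindent\textbf{Step 3: counting.}
A \emph{pattern} consists of indices $0\le i_1<\dots<i_p<n$ and $0\le j_1<\dots<j_p<n'$, together with transverse chambers $\fc_1,\dots,\fc_p$. Since $n'\le 2n$, there are at most $(8|W|)^n$ patterns.

Fix a pattern, and let $\mathcal H_k$ be the event \eqref{constraint} for $(i_k,j_k,\fc_k)$. Let $\mathcal S_k$ be the $\sigma$-algebra generated by $(g_t)_{t\le i_k\ell}$ and $(g'_t)_{t\le j_k\ell}$. The events $\mathcal H_1,\dots,\mathcal H_{k-1}$ and the two sets defining $\mathcal H_k$ are $\mathcal S_k$-measurable. Given $\mathcal S_k$, the two blocks tested by $\mathcal H_k$ are independent with law $\mu^\ell$. By \eqref{small},
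\[
\PP(\mathcal H_k\mid\mathcal S_k)\le e^{-(h_{\fc_k}+h_{-\fc_k}-2\eps)\ell}\le e^{-(h+\delta-2\eps)\ell}.
\]
Therefore $\PP(\mathcal H_1\cap\dots\cap\mathcal H_p)\le e^{-(h+\delta-2\eps)\ell p}$.

By Step 2, on $\mathcal E_m'$ all these events occur for some pattern with $p\ge(1-O(\eps))n$. Since $n\le T/\ell\le\eps T$, the number of patterns is $e^{O(\eps T)}$. Hence
\[
\PP(\mathcal E_m')\le e^{-(h+\delta-O(\eps))T},
\]
and $\mathcal E_m'$ is empty unless $m\le3T$. By \eqref{lower}, the events $\mathcal E'_m$ contribute at most $(3T+1)e^{-(\delta-O(\eps))T}$ to \eqref{sum}. It suffices to choose $\eps$ in (C1) so that the last term $O(\eps)$ is less than $\delta/2$.
\end{proof}

\section{Ancona inequality along generic sample paths}\label{sec:ancona}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $R,\theta,c$ from Proposition \ref{prop:detour}. By stationarity and Markov's inequality, the estimate
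\begin{equation}\label{quenched}
\wt(\cA(-m,n))\le e^{-c(m+n)/2}\,\cG(X_{-m},X_n)\qquad(m,n\ge0)
\end{equation}
fails with probability at most $Ce^{-c(m+n)/2}$. So there is a random variable $T_0$, with an exponential tail, such that \eqref{quenched} holds whenever $m+n\ge T_0$.

Choose $\kappa\in(0,1)$ with $A\kappa\le\min\{\theta/2,c/12\}$. Choose a constant $T_*$ with
\[
2AR+2\le\theta T_*/2,\qquad \cG(e,e)^2e^{6AR}\sum_{T\ge T_*}(T+1)e^{-cT/4}\le\tfrac12 .
\]
Put $T_1=\max\{T_0,T_*\}$, and define
\[
\Omega^\pm=\bigcup_{n\ge0}B(X_{\pm n},\kappa n+R)\supset\cN^\pm_\kappa .
\]

Let $x\in\Omega^-$ and $y\in\Omega^+$, and consider a trajectory from $x$ to $y$. Let $x'$ be its last point in $\Omega^-$. Let $y'$ be its first point in $\Omega^+$ from $x'$ on. Call the part from $x'$ to $y'$ the \emph{crossing}. The interior points of the crossing are at distance greater than $R$ from the whole sample path. Choose $m,n\ge0$ with
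\[
x'\in B(X_{-m},\kappa m+R),\qquad y'\in B(X_n,\kappa n+R),
\]
and put $T=m+n$ and $b=\kappa T+2R$.

Suppose first that $T\ge T_1$. Join $X_{-m}$ to $x'$, and $y'$ to $X_n$, by fixed trajectories of total length at most $Ab$ and total weight at least $e^{-Ab}$. Since $Ab+2\le\theta T$, this turns any crossing from $x'$ to $y'$ into an element of $\cA(-m,n)$, injectively. By \eqref{quenched} and \eqref{harnack}, the weight of all such crossings is at most
\[
e^{Ab}e^{-cT/2}\,\cG(X_{-m},X_n)\le e^{2Ab-cT/2}\,\cG(x',y').
\]
By \eqref{super}, $\cG(x,x')\cG(x',y')\cG(y',y)\le\cG(e,e)^2\cG(x,y)$. For given $m,n$ there are at most $e^{Ab}$ pairs $(x',y')$. So the trajectories from $x$ to $y$ with $T\ge T_1$ have weight at most
\[
\cG(e,e)^2\,\cG(x,y)\sum_{T\ge T_1}(T+1)\,e^{3A(\kappa T+2R)-cT/2}\le\tfrac12\,\cG(x,y).
\]

Every other trajectory has $m<T_1$, and so visits the ball $B(e,2T_1+R)$. Using \eqref{harnack} again,
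\[
\cG(x,y)\le2\sum_{z\in B(e,2T_1+R)}\cG(x,z)\,\cG(z,y)\le2e^{3A(2T_1+R)}\,\cG(x,e)\,\cG(e,y).
\]
This is \eqref{ancona}, and the logarithm of the constant has an exponential tail.
\end{proof}

\section{Application (I): walks satisfying the entropy condition}\label{sec:verify}

\subsection{A dense set of walks}
The idea of adding large elements with small total weight comes from \cite{KLP}, where it is used to lower the dimension of $\nu$. We add many elements in general position, so that any of the relevant flags nearly determines which one was used.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Since $\Gamma$ is Zariski dense, it contains a loxodromic element $\gamma$ \cite[Chapter 6]{BQ}. Let $\gamma^\pm$ be its attracting and repelling flags. Let $Z\subset\cF$ be the proper Zariski closed set of flags that fail to be opposite to at least one of $\gamma^+,\gamma^-$. Off $Z$, the maps $\gamma^{\pm n}$ converge locally uniformly to $\gamma^\pm$. Put $q=\dim\cF$, and fix a large integer $k$.

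For each flag $\zeta$, the set $\{v\in G:\zeta\in vZ\}$ is Zariski closed and proper. We can therefore choose $v_1,\dots,v_k\in\Gamma$ inductively, so that $v_jZ$ contains no irreducible component of any intersection of the previous sets $v_iZ$. Each new set then lowers the dimension of such an intersection. Hence no flag lies in more than $q$ of the sets $v_iZ$. By compactness there is $r>0$ such that, for every flag $\zeta$, the set
\[
I(\zeta)=\{i:\ d(\zeta,v_iZ)<r\}
\]
has at most $q$ elements. Again by compactness, there is $r'>0$ such that, if $i\notin I(\zeta)$, then $\zeta$ is opposite to every flag within $r'$ of $v_i\gamma^+$ or $v_i\gamma^-$. Finally, choose $n$ so large that
\[
d\bigl(v_i\gamma^{\pm n}v_i^{-1}\zeta,\ v_i\gamma^\pm\bigr)<r'\qquad\text{whenever }i\notin I(\zeta),
\]
and so that $\Sigma=\{v_i\gamma^{\pm n}v_i^{-1}:1\le i\le k\}$ is disjoint from $\supp\mu$. The set $\Sigma$ is symmetric and has $2k$ elements.

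Let $\mu'$ be any probability with support $\supp\mu\cup\Sigma$ that gives mass less than $1/k$ to each element of $\Sigma$. Consider the $\mu'$-walk. Fix $\fc\ne-\fa^+$ and put $\zeta=\zeta_\fc(\eta,\xi)$. Write $\xi=g_1\xi'$, with $\xi'$ independent of $g_1$.

Suppose that $g_1=v_i\gamma^{\pm n}v_i^{-1}$ and $i\notin I(\xi')$. Then $\xi$ is within $r'$ of $v_i\gamma^\pm$. Since $\zeta$ is not opposite to $\xi$, we get $i\in I(\zeta)$. The event that $g_1\in\Sigma$ has its index in $I(\xi')$ has probability at most $2q/k$. Outside this event, $g_1$ belongs to a list of at most $|\supp\mu|+2q$ elements determined by $\zeta$. Thus
\[
H(g_1\mid\zeta)\le\log2+\log(|\supp\mu|+2q)+\frac{2q}k\log(2k)\le H_0,
\]
where $H_0$ does not depend on $k$. It follows that $h_\fc\ge H(\mu')-H_0$ for all $\fc\ne-\fa^+$. On the other hand, $h\le H(\mu')$. So \eqref{cond} holds, for any $\varphi$ positive on $\fa^+\setminus\{0\}$, as soon as $H(\mu')>2H_0$.

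The measure $(1-t)\mu+t\,\mathrm{Unif}(\Sigma)$ has entropy at least $t\log(2k)$, so it meets all these requirements for large $k$. The requirements are open in the weights. Theorem \ref{thm:main} completes the proof.
\end{proof}

\subsection{Discrete subgroups of $\SL_3(\R)$}
Write $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ and $\chi_i=\lambda_i-\lambda_{i+1}$, so that $2\rho(\lambda)=2(\chi_1+\chi_2)$. A flag is a point on a line in the projective plane. Write $\xi=(p,l)$ and $\eta=(p',l')$. Let $\nu_1,\nu_2$ be the laws of $p,l$, and let $h_1,h_2$ be their Furstenberg entropies.

The four chambers other than $\pm\fa^+$ form two opposite pairs, with flags
\[
(p',\overline{pp'})\ \text{ and }\ (l\cap l',l),\qquad\qquad(l\cap l',l')\ \text{ and }\ (p,\overline{pp'}).
\]
The entropies of $(p,\overline{pp'})$ and $(l\cap l',l)$ are $h_1$ and $h_2$. Denote those of $(p',\overline{pp'})$ and $(l\cap l',l')$ by $k_1$ and $k_2$. Then $k_i\le h_i$. A line through the interiors of one opposite pair is the kernel of a form positive on $\fa^+\setminus\{0\}$, and it meets the other chambers only at $0$. So \eqref{cond} holds as soon as
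\begin{equation}\label{either}
k_1+h_2>h\qquad\text{or}\qquad k_2+h_1>h .
\end{equation}

We use the following known results. In them, the Furstenberg entropy of $\nu$ equals $h$, because $(\cF,\nu)$ is the Poisson boundary \cite{Led,Kai}.

\begin{thm}[Ledrappier--Lessa, Li--Pan--Xu]\label{thm:dim}
The measures $\nu,\nu_1,\nu_2$ are exact dimensional, and:
\begin{enumerate}
\item $k_i=\min\{\chi_i,h\}$ for $i=1,2$.
\item $\dim\nu_i=\dfrac{k_i}{\chi_i}+\dfrac{h_i-k_i}{\chi_1+\chi_2}$, and both summands lie in $[0,1]$.
\item For $\nu_2$-almost every $l$, the conditional law of $p$ given $l$ is exact dimensional, of dimension $(h-h_2)/\chi_1$.
\item There are $d_{ij}\in[0,1]$ with $\dim\nu=\sum_{i<j}d_{ij}$ and $h=\sum_{i<j}d_{ij}(\lambda_i-\lambda_j)$.
\end{enumerate}
\end{thm}

Items (2)--(4) are contained in \cite[Theorem 1.6 and Corollary 2.5]{LL}; see also \cite{Rap,Lessa}. For (1), the projection of $\nu_1$ from a typical point $p'$ has dimension $k_1/\chi_1$, by \cite[Theorem 1.6]{LL}. By \cite[Theorem 1.8]{LPX}, which applies to discrete groups, this dimension is $\min\{1,h/\chi_1\}$. The case $i=2$ follows by applying $g\mapsto{}^tg^{-1}$.

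We also need a special case of the Furstenberg set estimate \cite{RW}. \emph{If a planar set meets every line of a family of Hausdorff dimension at least $1$ in a set of Hausdorff dimension $1$, then it has Hausdorff dimension $2$.}

\begin{proof}[Proof of Theorem \ref{thm:ranktwo} for $\SL_3(\R)$]
Suppose that both inequalities in \eqref{either} fail. By (1), $h_i\ge k_i>0$ for $i=1,2$. Hence $k_1,k_2<h$, and (1) gives $k_i=\chi_i$. Therefore
\[
h-h_2\ge\chi_1,\qquad h-h_1\ge\chi_2 .
\]
By (3), the conditional law of $p$ on almost every line $l$ has dimension $1$. By (2), $\dim\nu_2\ge1$.

Let $F$ be a Borel set of full $\nu_1$-measure and of Hausdorff dimension $\dim\nu_1$. It has full conditional measure on $\nu_2$-almost every line, so it meets these lines in sets of dimension $1$. The Furstenberg set estimate gives $\dim\nu_1=2$. By (2), $h_1=2\chi_1+\chi_2$, and so
\[
h\ge h_1+\chi_2=2\rho(\lambda).
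\]
Thus $h<2\rho(\lambda)$ implies \eqref{either}, and Theorem \ref{thm:main} applies. By (4), $h<2\rho(\lambda)$ is equivalent to $\dim\nu<3$.

Finally, let $\psi_\Gamma$ be the growth indicator of $\Gamma$. The Cartan projection of $X_n$ is $n\lambda+o(n)$. By (R4), any set carrying half of $\mu^n$ has at least $e^{(h-o(1))n}$ elements. Hence $h\le\psi_\Gamma(\lambda)$. If $\Gamma$ is not a lattice, then $\psi_\Gamma<2\rho$ on the interior of $\fa^+$, by Quint's theorem \cite{Quint}; see \cite[Theorem 7.1]{LO}.
\end{proof}

\subsection{Irreducible lattices in $\SL_2(\R)\times\SL_2(\R)$}

\begin{proof}[Proof of Theorem \ref{thm:ranktwo} in the product case]
Let $\chi_1,\chi_2$ be the values of the two positive roots on $\lambda$, so that $2\rho(\lambda)=\chi_1+\chi_2$. The entropies of the two chambers other than $\pm\fa^+$ are the Furstenberg entropies $h_1,h_2$ of the marginals $\nu_1,\nu_2$ of $\nu$.

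By arithmeticity, we may conjugate $\Gamma$ so that its matrix entries are algebraic. Each projection to $\SL_2(\R)$ has finite kernel on $\Gamma$, so the projected walk has asymptotic entropy $h$. For finitely supported Zariski dense walks on $\SL_2(\R)$ with algebraic entries, Hochman--Solomyak \cite{HS} prove that
\[
\dim\nu_i=h_i/\chi_i=\min\{1,h/\chi_i\}.
\]
Thus $h_1+h_2=\min\{h,\chi_1\}+\min\{h,\chi_2\}$. This exceeds $h$ when $h<\chi_1+\chi_2$, so \eqref{cond} holds.
\end{proof}

\section{Application (II): the partial boundary map}\label{sec:map}

Almost surely, $\cK(\cdot,X_n)$ converges to a minimal harmonic function \cite[\S24]{Woess}. Since $(\cF,\nu)$ is the Poisson boundary, the limit is
\[
\cK_\xi(x)=\frac{d\,x\nu}{d\nu}(\xi).
\]
For the same reason, $\xi\mapsto\cK_\xi$ is equivariant and injective on a $\Gamma$-invariant set of full measure.

\begin{prop}\label{prop:conv}
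Assume that $\mu$ has the generic Ancona property with constant $\kappa$. Almost surely, every sequence $y_j\to\infty$ in $\cN^+_{\kappa/2}$ converges to $\cK_\xi$ in the Martin compactification.
\end{prop}

\begin{proof}
By ergodicity there is a constant $C_*$ such that, almost surely, there are infinitely many $k>0$ for which \eqref{ancona} holds around $X_k$ with constant $C_*$.

Write $y_j\in B(X_{n_j},\kappa n_j/2)$, so that $n_j\to\infty$. Fix $x\in\Gamma$, and take such a $k$ with $\kappa k\ge d_S(e,x)$. Then $x$ lies in the backward linear neighborhood based at $X_k$. Once $n_j\ge2k$, the point $y_j$ lies in the forward one. By \eqref{ancona} and \eqref{super},
\[
\cK(x,y_j)\le\frac{C_*\,\cG(x,X_k)\,\cG(X_k,y_j)}{\cG(e,e)^{-1}\,\cG(e,X_k)\,\cG(X_k,y_j)}=C_*\,\cG(e,e)\,\cK(x,X_k).
\]
Let $f$ be a limit point of $\cK(\cdot,y_j)$. It is harmonic because $\mu$ has finite support. Letting $j\to\infty$ and then $k\to\infty$ gives $f\le C_*\cG(e,e)\cK_\xi$. Since $\cK_\xi$ is minimal and $f(e)=1$, we conclude that $f=\cK_\xi$.
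\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:map} and Corollary \ref{cor:visual}]
By Theorems \ref{thm:dense} and \ref{thm:ranktwo}, it suffices to treat measures with the generic Ancona property. For a cocompact lattice, and for an irreducible lattice by \cite{LMR}, there is $A'$ with
\begin{equation}\label{undistorted}
d_S(x,y)\le A'\,d_{\mathbb X}(xo,yo)+A'\qquad(x,y\in\Gamma).
\end{equation}
Moreover, $d_{\mathbb X}(X_no,c_\xi(n))=o(n)$ almost surely \cite{Kai87}. Choose $\kappa'<\min\{|\lambda|,\kappa/(2A')\}$. A sequence as in the theorem then tends to infinity and eventually lies in $\cN^+_{\kappa/2}$. By Proposition \ref{prop:conv}, it converges to $\partial\Psi(\xi):=\cK_\xi$. This holds for all $\xi$ in a set of full measure, and intersecting its $\Gamma$-translates gives $\Lambda$.

Now let $\Gamma$ be cocompact and $\xi=kP\in\Lambda$. For $b\in\fa^+$ with $|b-\lambda|<\kappa'$, take orbit points at bounded distance from the ray $k\exp(tb)o$. They converge to $\partial\Psi(\xi)$ in the Martin compactification. Their visual limit depends on the direction of $b$, which can vary because $\dim\fa\ge2$.
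\end{proof}

\section{The inequality forces singularity}\label{sec:singular}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
By uniqueness of the stationary measure, each of $\nu,\check\nu$ is either singular or absolutely continuous. Suppose that both are absolutely continuous. We will find infinitely many good points side by side in one flat, and show that the conditioned walk cannot visit them all.

The walk conditioned on $\xi$ has Green function
\[
\cG_\xi(x,y)=\cG(x,y)\,\cK_\xi(y)/\cK_\xi(x),
\]
and $\cG_{g\xi}(gx,gy)=\cG_\xi(x,y)$. Say that a sequence $x_n\in\Gamma$ \emph{tracks} $\eta$ if $x_no$ is at distance $o(n)$ from the point at time $n$ on the Lyapunov ray of $\eta$ for the reversed walk. This notion is $\Gamma$-equivariant, and $X_{-n}$ almost surely tracks $\eta$. By \eqref{undistorted}, every sequence tracking $\eta$ eventually lies in $\cN^-_\kappa$. Taking $y=X_m$ in \eqref{ancona} and letting $m\to\infty$ gives
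\[
\cG_\xi(x,e)\ge1/C(\omega)\qquad\text{for all }x\in\cN^-_\kappa .
\]

Choose $s\in\fa\setminus\{0\}$ and a linear form $\varphi$ with $\varphi(s)=0$ and $\varphi(\lambda)=1$. Put $\Pi_\xi=\{y\in\Gamma:|\varphi(a_\xi(y))|\le4\|\varphi\|\}$. Lemma \ref{lem:LD}, with $\eps$ small, shows that
\[
\EE\sum_{y\in\Pi_\xi}\cG_\xi(e,y)=\sum_{n\ge0}\PP(X_n\in\Pi_\xi)<\infty .
\]
Hence there are a constant $C_1$ and a compact set $E\subset\cF^{(2)}$, of positive $\check\nu\otimes\nu$-measure, such that for every $(\eta,\xi)\in E$:
\begin{enumerate}
\item some sequence tracks $\eta$, and every such sequence satisfies $\liminf\cG_\xi(x_n,e)\ge1/C_1$;
\item $\sum_{y\in\Pi_\xi}\cG_\xi(e,y)\le C_1$.
\end{enumerate}

Let $\widetilde E$ be the set of elements $u\exp(a)$, where $u$ is a frame of a pair in $E$ and $|a|\le1$. It is compact. By absolute continuity, it has positive Haar measure. Apply Poincar\'e recurrence to right translation by $\exp(s)$ on $\Gamma\backslash G$. We obtain $g=u\exp(a)\in\widetilde E$, integers $n_j\to\infty$, and distinct elements $z_j\in\Gamma$, with $z_j^{-1}g\exp(n_js)\in\widetilde E$.

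Let $(\eta,\xi)$ be the pair with frame $u$. Then $(z_j^{-1}\eta,z_j^{-1}\xi)\in E$ for all $j$. By \eqref{frame}, $|a_\xi(z_j)-n_js|\le2$. Consequently $z_i^{-1}z_j\in\Pi_{z_i^{-1}\xi}$ for all $i,j$.

Take an integer $m>C_1^2$ and a sequence $x_n$ tracking $\eta$. Property (1), applied to each of the pairs $(z_j^{-1}\eta,z_j^{-1}\xi)$, gives
\[
\liminf_{n\to\infty}\sum_{j=1}^m\cG_\xi(x_n,z_j)\ge m/C_1>C_1 .
\]
On the other hand, stop the conditioned walk at its first visit to $\{z_1,\dots,z_m\}$. Property (2) then gives, for every $n$,
\[
\sum_{j=1}^m\cG_\xi(x_n,z_j)\le\max_{i\le m}\sum_{j=1}^m\cG_\xi(z_i,z_j)\le C_1 .
\]
This contradiction proves the theorem.
\end{proof}

\end{document}
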